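# Minimax Rates for One-Bit Total Variation Denoising over Arbitrary Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** One Bernoulli variable is observed at each of the $n$ nodes of a network, and the success probabilities have bounded total variation (TV). We determine the minimax squared risk up to universal constants, for every graph and every TV radius. The answer is given by packings of vertex sets with small boundary. The same quantity yields a new risk bound for the one-bit TV denoiser of Donnat, Klopp and Verzelen. On every graph, that denoiser is within a factor of order $(\log n\log\log n)^{1/2}$ of the minimax risk, whenever this risk is at least $\log n$. The power $1/2$ of $\log n$ cannot be lowered. On the two-dimensional grid the exact factor is $(\log n)^{1/4}$.

## 1. Introduction

Infection statuses on a contact network give a single bit per individual, so infection probabilities can only be estimated by pooling across contacts. Donnat, Klopp and Verzelen (2024) do this with a total variation penalty. For a connected graph and any edge set $T$, their main theorem states that, with probability at least $1-\delta$,
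$$
\|\widehat p-p^*\|_2^2\le \frac{16\rho^2|T|}{\kappa_T^2}\log^2\frac{4n^2}{\delta}+4\sqrt2\,\rho\,\|(Dp^*)_{T^c}\|_1\log\frac{4n^2}{\delta}+\frac{4\|p^*\|_0}{n}\log\frac4\delta. \tag{1}
$$
Here $D$ is the incidence matrix, $\rho$ is the largest Euclidean norm of a column of $D^\dagger$, and $\kappa_T$ is a compatibility factor. Since Bernoulli noise is sub-Gaussian, the argument of Hütter and Rigollet (2016) replaces $\rho\log n$ by $\rho\sqrt{\log n}$.

Neither bound gives the right rate in general. A single bottleneck can make $\rho$ of order $\sqrt n$, and a logarithmic gap remains even on grids. Sadhanala, Wang and Tibshirani (2016) left the minimax rate over general graphs open. We solve that problem and measure how far the TV denoiser is from the optimum.

### Contributions

Theorem 1 gives the minimax risk over the TV ball up to universal constants, with no assumption on the graph or the radius. Theorem 2 replaces $\rho$ in (1) by a quantity that gives the correct worst-case rate on every graph, up to logarithms. Theorem 3 shows that a logarithmic loss belongs to the TV denoiser itself, so reaching the rate of Theorem 1 requires a different estimator.

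### Notations

The graph $G=(V,E)$ has $n\ge3$ vertices and $m$ edges. For $S\subset V$, $\partial S$ is the set of edges with exactly one end in $S$, and $f(S)=\sum_{x\in S}f_x$. The constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, are universal unless stated otherwise. We write $I(\cdot\,;\cdot)$ for mutual information. We often use the coarea formula $\|Df\|_1=\int|\partial\{f>u\}|\,du$.

## 2. Signal denoising

We observe $Y=p^*+\xi$, with independent coordinates $y_x\sim\mathrm{Bernoulli}(p_x^*)$. The one-bit TV denoiser is
$$
\widehat p_\lambda=\arg\min_{p\in\mathbb R^n}\Big\{\frac1n\|Y-p\|_2^2+\lambda\|Dp\|_1\Big\}.
$$
As in Hütter and Rigollet (2016), let $\kappa_T=\inf_{p\in\mathbb R^n}\sqrt{|T|}\,\|p\|_2/\|(Dp)_T\|_1$ and $\kappa_\emptyset=1$. With $\Theta(v)=\{p\in[0,1]^n:\|Dp\|_1\le v\}$, set
$$
R^*(v)=\inf_{\widetilde p}\sup_{p^*\in\Theta(v)}\mathbb E\|\widetilde p-p^*\|_2^2,\qquad
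R_{\rm TV}(v)=\inf_{\lambda\ge0}\sup_{p^*\in\Theta(v)}\mathbb E\|\widehat p_\lambda-p^*\|_2^2 .
$$
The first infimum is over all estimators. Two definitions describe the relevant geometry.

**Definition 1 (Admissible set).** Let $\tau>0$ and $v\in(0,\infty]$. A nonempty set $S\subset V$ is *admissible* if $\tau|\partial S|\le|S|$ and $\tau|\partial S|^2\le v|S|$. Its *weight* is
$$w(S)=\exp\big(-\tau^2|\partial S|^2/|S|\big).$$

**Definition 2 (Packing weight).** Sets $S_1,\dots,S_q$ form a *packing* if there are pairwise disjoint sets $S_i'\subset S_i$ with $|S_i'|\ge|S_i|/2$. We denote by $\mathcal N(\tau,v)$ the largest total weight of a packing of admissible sets.

Admissibility says that the bump $(\tau|\partial S|/|S|)\mathbf 1_S$ lies in $\Theta(v)$. The weight is a Gaussian-type estimate of the chance that $\xi(S)$ exceeds $\tau|\partial S|$. Clearly $1\le\mathcal N\le n$, and $\mathcal N$ is nonincreasing in $\tau$.

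**Theorem 1 (Minimax risk on any network).** *For every graph and every $v\in(0,\infty)$,*
$$
R^*(v)\asymp\Psi(v):=\inf_{\tau>0}\{\tau v+\mathcal N(\tau,v)\}.
$$

Appendix B contains the proof. It also covers standard Gaussian noise with $p^*\in\mathbb R^n$. There the same formula holds once the condition $\tau|\partial S|\le|S|$ is deleted.

**Theorem 2 (Risk bound for the one-bit TV denoiser).** *Fix $\delta\in(0,1)$, $T\subset E$, $\tau>0$ and $v\in(0,\infty]$ with $\tau v\ge1$. Suppose that*
$$
n\lambda\ge C\tau\sqrt{\log n}\,\Big(\log\log n+\frac{\log n}{\tau v}\Big)^{1/2}.
$$
*Then, for every $p^*\in[0,1]^n$, with probability at least $1-\delta$,*
$$
\|\widehat p_\lambda-p^*\|_2^2\le\frac{2(n\lambda)^2|T|}{\kappa_T^2}+2n\lambda\|(Dp^*)_{T^c}\|_1+C\mathcal N(\tau,v)+8\log\frac1\delta. \tag{2}
$$
*If $G$ is connected, (2) also holds for $n\lambda\ge C\rho\sqrt{\log n}$, with $1$ in place of $\mathcal N(\tau,v)$.*

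The proof is in Appendix C. The last assertion is the Hütter–Rigollet bound. With it, (2) contains (1), up to constants and the factor $\|p^*\|_0/n$ in the final term of (1).

Taking $T=\emptyset$ and $\tau=2\Psi(v)/v$, for which $\mathcal N(\tau,v)\le2\Psi(v)$, gives the following comparison.

**Corollary 1.** *For every graph and every $v\in(0,\infty)$,*
$$R_{\rm TV}(v)\lesssim R^*(v)\sqrt{\log n\,\log\log n}+\sqrt{R^*(v)}\,\log n .$$

We now evaluate $\Psi$ on specific graphs. Monotonicity gives $\Psi(v)\ge\min\{\tau v,\mathcal N(\tau,v)\}$ for every $\tau$. Also, a packing contains at most three sets of size greater than $n/2$.

**Case 1: Grids.** Fix the dimension $d\ge2$, on which constants may depend, and let $\log n\le v\le n$. Sets with $|S|\le n/2$ satisfy $|\partial S|\gtrsim|S|^{1-1/d}$ (Bollobás and Leader, 1991). The admissible ones therefore have $|S|\gtrsim\tau^d$, and $\mathcal N\le3+ne^{-c\tau^d}$.

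Conversely, take $\tau=c\{\log(en/v)\}^{1/d}$ and $n$ large. Disjoint cubes of side $s=\lceil2d\tau\rceil$ are admissible, so $\mathcal N\gtrsim ns^{-d}e^{-s^d}\gtrsim\tau v$. Hence
$$R^*(v)\asymp v\{\log(en/v)\}^{1/d}.$$
For $d=2$, (1) gives $v(\log n)^{3/2}$ and Hütter and Rigollet give $v\log n$. For $d\ge3$, the exponent $1/d$ is smaller than the Gaussian exponent $1/2$.

**Case 2: Complete graphs, stars and random graphs.** Suppose that $|\partial S|\ge h|S|$ whenever $|S|\le n/2$, and that the average degree $\bar d$ is $O(h)$. This covers complete graphs, stars, and random graphs whose spectral gap is of the order of their degree. Then $\mathcal N(2/h,v)\le3$. If $v\ge2\bar d$, singletons give $\mathcal N(1/(2\bar d),v)\ge n/(2e)$. Hence
$$R^*(v)\asymp1+\min(v/h,\,n).$$
The TV denoiser attains this rate (Appendix C.1), whereas (1) has an extra factor $\log n$.

**Case 3: Paths.** In a connected graph, every $S\ne V$ has $w(S)\le|S|/\tau^2$, so $\mathcal N\le3+2n/\tau^2$. On the path, intervals of length $\lceil4\tau^2\rceil$ match this at $\tau=(n/v)^{1/3}$. We recover the classical rate $n^{1/3}v^{2/3}$ for $1\le v\le n$. Theorem 2 gives it up to logarithms, while (1) with $T=\emptyset$ gives $v\sqrt n\log n$.

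**Discussion.** A single poorly connected set can make $\rho$ large, and $\rho$ multiplies the entire total variation. In $\Psi$, such a set adds at most one to the weight of a packing.

## 3. The price of the total variation penalty

No deterministic tuning makes the TV denoiser minimax on all graphs.

**Theorem 3 (Suboptimality of the TV denoiser).** *Let $n$ be large enough and $\log n\le v\le\sqrt n$.*

1. *On the two-dimensional grid, $R_{\rm TV}(v)\asymp v(\log n)^{3/4}$, while $R^*(v)\asymp v(\log n)^{1/2}$.*
2. *On an infinite sequence of connected graphs, $R_{\rm TV}(v)\gtrsim v\log n$, while $R^*(v)\lesssim v(\log n)^{1/2}$.*

The proof is in Appendix D. By part 2, the factor multiplying $R^*(v)$ in Corollary 1 is sharp except possibly for $\sqrt{\log\log n}$. We have not settled whether that factor is needed.

The upper bound in Theorem 1 comes from the minimax theorem. The resulting estimator depends on $v$, and we do not know an efficient algorithm attaining $\Psi(v)$ on every graph.

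## 4. Related works

**Total variation denoising.** Wang et al. (2016) and Hütter and Rigollet (2016) give upper bounds on general graphs. Sadhanala et al. (2016) give a lower bound in terms of the maximum degree, which matches these on grids up to logarithms. Padilla et al. (2018) prove the bound $n^{1/3}v^{2/3}$ on all connected graphs and show that it is sharp on trees of bounded degree. Fan and Guan (2018) treat $\ell_0$ classes. Neykov (2023) expresses Gaussian minimax rates over convex sets through local metric entropy, which must then be computed for the set at hand.

In two dimensions, the wavelet estimates of Cohen et al. (1999) offer another route to the exponent $1/2$. The exponent $3/4$ originates with Leighton and Shor (1989) and Ding and Wirth (2023). Zhang (2026) brought it to TV denoising, for piecewise constant images. The upper bound on $R_{\rm TV}$ in Theorem 3 is a direct consequence of the same estimate.

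**Cuts and metrics.** Our proofs borrow several tools. Lemma 2 is in the spirit of spreading metrics (Even et al., 2000). Proposition 1 uses the rounding of Calinescu, Karloff and Rabani (2005) and the sampling lemma of Karger, Klein and Tarjan (1995). The passage through level sets resembles Ledoux (2003), and the lower bound uses sparse priors as in Donoho and Johnstone (1994).

Appendix C uses spectral embeddings as in Lee, Oveis Gharan and Trevisan (2014), and the distance to the dual ball as in Oymak and Hassibi (2016). The graphs in Theorem 3 are decorated diamond lattices (Derrida and Griffiths, 1989).

## Appendix A. Isoperimetric lemmas

Fix $\tau$ and $v$ with $k:=\tau v\ge1$, and write $\mathcal N=\mathcal N(\tau,v)$.

**Lemma 1.** *There is $M:V\to[0,1]$ with $M(V)\le\mathcal N$ and the following properties.*

*(a) If $S$ is admissible, then $M_x\ge w(S)/|S|$ on more than half of $S$.*

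*(b) If $0<u\le k$ and $M_x\le e^{-u}/|S|$ on at least half of a nonempty set $S$, then $\tau|\partial S|\ge\min\{|S|,\sqrt{u|S|}\}$.*

*Proof.* Scan the admissible sets in decreasing order of $w(S)/|S|$. Retain $S$ if at least half of its vertices lie in no previously retained set, and put $M=w(S)/|S|$ on those vertices. Put $M=0$ on vertices that are never covered. The retained sets form a packing, so $M(V)\le\mathcal N$. Property (a) holds by construction.

For inadmissible $S$, the conclusion of (b) follows from Definition 1. For admissible $S$, (a) forces $w(S)\le e^{-u}$. ∎

Adjoin to $V$ an isolated point $o$. Let $d$ be a pseudometric on $V\cup\{o\}$, and write $|d|=\sum_{xy\in E}d(x,y)$. Given masses $\nu_x\ge0$ on $V$, set $\nu_o=\infty$.

Let $r_x(\alpha)$ be the smallest radius of a closed ball about $x$ of mass at least $\alpha$. It is 1-Lipschitz in $x$ and at most $d(x,o)$. The open ball of this radius lies in $V$ and has mass less than $\alpha$. Unrestricted sums over $x$ run over $V$.

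**Lemma 2.** *Let $\mu,\eta:V\to[0,\infty)$ and $\phi\ge0$. Suppose that $\mu(S)\le\phi|\partial S|+\eta(S)$ whenever $\nu(S)<\alpha$. Then*
$$\sum_x\mu_xr_x(\alpha)\le2\sum_x\mu_xr_x(\alpha/256)+C\phi|d|+C\sum_x\eta_x\,d(x,o).$$

*Proof.* Write $r_x=r_x(\alpha)$. For $z\in V$, put $f_z(x)=\{r_x/2-d(x,z)\}_+$. If $f_z(x)>0$, then $d(x,z)<\min(r_x,r_z)$. The support of $f_z$ thus has mass less than $\alpha$, and the coarea formula gives
$$\sum_x\mu_xf_z(x)\le\phi\|Df_z\|_1+\sum_x\eta_xf_z(x).$$
Multiply by $\nu_z$ and sum over $z$. For an edge $xy$, the contributing points $z$ have total mass less than $2\alpha$, and $|f_z(x)-f_z(y)|\le\frac32d(x,y)$. Hence $\sum_z\nu_z\|Df_z\|_1\le3\alpha|d|$. The lemma now follows from
$$\frac{\alpha}{256}\Big\{\frac{r_x}2-r_x(\alpha/256)\Big\}\le\sum_z\nu_zf_z(x)\le\alpha\,d(x,o).\qquad∎$$

Define $X(\beta)=\sum_x\min\{(\beta M_x)^{1/2},(\beta M_x)^2\}$. For $s\le1$ and $\epsilon>0$,
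$$
X(s\beta)\le\sqrt s\,X(\beta),\qquad\sum_{\theta\in\epsilon2^{\mathbb Z}}\theta^2X(\theta^{-2})\lesssim M(V)\le\mathcal N. \tag{3}
$$
The second bound follows by summing two geometric series at each vertex.

**Lemma 3.** *Let $k<\infty$, $\beta\ge1$ and $d(\cdot,o)\le1$. Let $L:V\to[1,2k]$ satisfy $M_x\le e^{-L_x}/\beta$ whenever $L_x>1$. For the masses $\nu=1/L$,*
$$\sum_xr_x(\beta)\lesssim\beta^{1/8}\sum_xr_x(1/4)+\tau\sqrt\beta\,|d|+X(\beta).$$

*Proof.* Let $1/4\le\alpha\le\beta$ and $0<\nu(S)<\alpha$. We claim that
$$|S|\le3\tau\sqrt\alpha\,|\partial S|+2\,|S\cap\{M>1/(25\alpha)\}|. \tag{4}$$
Put $\bar L=|S|/\nu(S)\le2k$.

Suppose first that $\bar L\ge9$. By Markov's inequality, $L_x\ge\bar L/2$ on at least half of $S$. There $M_x|S|\le\bar Le^{-\bar L/2}\le e^{-\bar L/4}$. Lemma 1(b) with $u=\bar L/4$ gives $\tau|\partial S|\ge|S|/(2\sqrt\alpha)$.

Suppose next that $\bar L<9$, so that $|S|<9\alpha$. If the last term of (4) is smaller than $|S|$, Lemma 1(b) applies with $u=1$. It gives $\tau|\partial S|\ge\sqrt{|S|}\ge|S|/(3\sqrt\alpha)$. This proves (4).

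Now apply Lemma 2 at $\alpha_j=\beta\,256^{-j}$ for $j=0,\dots,J-1$, where $J$ is the first index with $\alpha_J<1/4$. We have $2^J\lesssim\beta^{1/8}$ and $\sum_j2^j\sqrt{\alpha_j}\le2\sqrt\beta$. Finally,
$$\sum_x\sum_{j\ge0}2^j\,\mathbf 1\{25\beta M_x>256^j\}\lesssim X(\beta).\qquad∎$$

## Appendix B. Proof of Theorem 1

### B.1 Encoding a random set

The main step shows that a random set with small boundary can be approximated using little information.

**Proposition 1.** *Let $1\le k<\infty$ and $0<\theta\le\epsilon\le1$. For a random set $A\subset V$, put*
$$N_\theta=\{x:M_x>\theta^2e^{-2k}\},\qquad\mathcal E=\tau\theta^{-1}\mathbb E|\partial A|+X(\theta^{-2}).$$
*There is a random set $\widehat A$, coupled with $A$, such that*
$$
\mathbb E|\widehat A\triangle(A\cap N_\theta)|\lesssim\epsilon^{1/8}\mathbb E|A|+\mathcal E,\qquad
I(A;\widehat A)\lesssim\theta^2\big(\epsilon^{-1}\mathbb E|A|+\epsilon^{-2}\mathcal E\big).
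$$

*Proof.* **Step 1: rounding to cells.** Let $d(x,y)=\Pr\{\mathbf 1_A(x)\ne\mathbf 1_A(y)\}$, with $o\notin A$, so that $|d|=\mathbb E|\partial A|$. Put $a=\theta^{-3/2}$, and let $r_x=r_x(a)$ for unit masses. Lemma 3 with $L\equiv1$, together with (3), gives $\sum_xr_x\lesssim\theta^{1/4}\mathcal E$.

Scan the points in increasing order of $r$, starting with $o$. Call $z$ a centre if it is at distance greater than $4r_z$ from all earlier centres. Every $x$ is within $4r_x$ of a centre, and distinct centres satisfy $d(z,z')>4\max(r_z,r_{z'})$.

Draw $U$ uniformly from $(0,1/2)$ and, independently, a uniform ordering of the points. Let $x^*$ be the first point within distance $Ur_x$ of $x$. Let $\sigma(x)$ be the centre nearest to $x^*$, with a fixed rule for ties. Then $d(x,\sigma(x))\le7r_x$.

If $z$ is a centre and $d(x,z)\le r_z$, then $d(x^*,z)\le2r_z$, so $\sigma(x)=z$. Hence each *cell* $\sigma^{-1}(z)$ with $z\ne o$ contains at least $a$ vertices.

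We claim that $\mathbb E\,d(\sigma(x),\sigma(y))\lesssim d(x,y)\log(2a)$. Assume $r_x\le r_y$. The distance $d(\sigma(x),\sigma(y))$ is at most $8d(x,y)+14r_x$, and it vanishes when $x^*=y^*$. So we may assume $r_x>0$ and bound $\Pr(x^*\ne y^*)$.

Order the points $z$ by the smaller of the ratios $d(x,z)/r_x$ and $d(y,z)/r_y$. Fewer than $2a$ points have this minimum below $1/2$, and for these the two ratios differ by at most $3d(x,y)/(2r_x)$. If $x^*\ne y^*$, the first point of the union of the two balls lies in only one of them. For this to be the $j$th point of our list, $U$ must fall between its two ratios, and it must precede the previous $j-1$ points in the random ordering. Thus
$$\Pr(x^*\ne y^*)\le\sum_{j<2a}\frac{3d(x,y)}{j\,r_x},$$
which proves the claim.

Fix a realization of $\sigma$ for which $\sum_{xy\in E}d(\sigma(x),\sigma(y))$ is at most its mean. The set $A'=\{x\in V:\sigma(x)\in A\}$ is a union of at most $|A'|/a$ cells, and
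$$\mathbb E|A\triangle A'|\lesssim\theta^{1/4}\mathcal E,\qquad\mathbb E|\partial A'|\lesssim|d|\log(2a). \tag{5}$$

**Step 2: merging cells.** Put $\zeta=\tau\theta/\log(2a)$. Given $A$, attach independent unit-rate exponential clocks to the edges outside $\partial A'$. Let $Z$ be the set of edges that ring before time $\zeta$. The conditional law of $Z$ has Kullback–Leibler divergence $\zeta|\partial A'|$ from the law with clocks on all edges. Therefore
$$I(A;Z)\le\zeta\,\mathbb E|\partial A'|\lesssim\theta^2\mathcal E. \tag{6}$$

Merge cells along the edges of $Z$, and call the resulting classes *blocks*. Each block is contained in $A'$ or disjoint from it. As time runs, the number of classes inside $A'$ drops at a rate equal to the number of edges between them. That rate is nonincreasing, so its conditional mean at time $\zeta$ is at most $|A'|/(a\zeta)$. Summing over blocks $W$,
$$\mathbb E\sum_{W\subset A'}|\partial W|\le\mathbb E|\partial A'|+2\,\mathbb E|A'|/(a\zeta). \tag{7}$$

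Define
$$L_x=\max[1,\min\{2k,\log(\theta^2/M_x)\}],\qquad d_Z(x,y)=\Pr\{\mathbf 1_A(x)\ne\mathbf 1_A(y)\mid Z\}.$$
Let $r^Z$ denote the radii for $d_Z$ and $\nu=1/L$, and let $e_x=\Pr(x\in A\triangle A'\mid Z)$. There are two kinds of block.

- If $L_y>|W|$ on at least half of $W$, then $M_y\le e^{-|W|}\le e^{-|W|/2}/|W|$ there. Lemma 1(b) gives $|W|\le\sqrt2\,\tau|\partial W|$. For $x\in W$ we use $r_x^Z(1/4)\le d_Z(x,o)\le e_x+\Pr(x\in A'\mid Z)$.
- Otherwise, at least a quarter of $W$ satisfies both $L_y\le|W|$ and $e_y\le4e(W)/|W|$. These vertices have mass at least $1/4$. Since $d_Z(x,y)\le e_x+e_y$ within a block, $\sum_{x\in W}r_x^Z(1/4)\le5e(W)$.

Combining the two cases with (5), (7) and $\log(2a)\lesssim\theta^{-1/8}$ yields
$$\mathbb E\sum_xr_x^Z(1/4)\le5\,\mathbb E|A\triangle A'|+\sqrt2\,\tau\,\mathbb E\sum_{W\subset A'}|\partial W|\lesssim\theta^{1/4}\mathcal E+\theta^{3/8}\mathbb E|A|.$$
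Since $\mathbb E|d_Z|=|d|$, Lemma 3 with $\beta=\theta^{-2}$ gives
$$\mathbb E\sum_xr_x^Z(\theta^{-2})\lesssim\mathcal E+\theta^{1/8}\mathbb E|A|. \tag{8}$$

**Step 3: sampling.** Independently of $(A,Z)$, form a set $\mathcal U$ containing each $z\in V$ independently with probability $1-\exp\{-\theta^2/(\epsilon L_z)\}$. Assign every vertex to a $d_Z$-nearest point of $\mathcal U\cup\{o\}$. Given $Z$, the mean distance from $x$ to its assigned point is at most
$$r_x^Z(\theta^{-2})+e^{-1/\epsilon}\Pr(x\in A\mid Z). \tag{9}$$
Let $V_z$ be the set of vertices of $N_\theta$ assigned to $z$, and define
$$\mathcal U'=\{z\in\mathcal U:z\in N_\theta\text{ or }|V_z|\ge\epsilon^2/\theta^2\},\qquad\widehat A=\bigcup_{z\in\mathcal U'\cap A}V_z.$$
Using $\mathcal U'$ instead of $\mathcal U$ loses at most $\epsilon^2\theta^{-2}\,\mathbb E|\mathcal U\cap A|\le\epsilon\,\mathbb E|A|$ vertices on average. With (8) and (9), this proves the first assertion.

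Given $(Z,\mathcal U)$, encode $\mathcal U'\cap A$ using the product law that includes $z$ with odds $e^{-2L_z}$. Its conditional entropy is at most
$$\mathbb E\sum_{z\in\mathcal U\cap A}2L_z+\mathbb E\sum_{z\in\mathcal U'}e^{-2L_z}.$$
The first term is at most $2\theta^2\epsilon^{-1}\mathbb E|A|$. At most $\theta^2\epsilon^{-2}|N_\theta|$ points of $\mathcal U'$ lie outside $N_\theta$, and they have $L_z=2k$. So the second term is at most
$$2\theta^2\epsilon^{-2}\sum_{x\in N_\theta}e^{-2L_x}\le2\theta^2\epsilon^{-2}X(\theta^{-2}).$$
Since $\widehat A$ is a function of $(Z,\mathcal U,\mathcal U'\cap A)$, adding (6) proves the second assertion. ∎

### B.2 Upper bound

Estimators with values in $[0,1]^n$ form a compact convex set, on which the risk is continuous and convex. By the minimax theorem, it suffices to bound the Bayes risk of each finitely supported prior on $\Theta(v)$. That risk equals $\frac12\mathbb E\|p-p'\|_2^2$, where $p,p'$ are conditionally independent draws from the posterior.

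Both $(p,Y)$ and $(p',Y)$ follow the model. Writing $p-p'=(Y-p')-(Y-p)$, the Cauchy–Schwarz inequality and Hoeffding's lemma give
$$\mathbb E\,e^{\langle u,p-p'\rangle}\le e^{\|u\|_2^2/2}\qquad(u\in\mathbb R^n). \tag{10}$$
Let $\epsilon$ be a small universal constant and $K=\epsilon^{-3}$. We show that, for a universal $k_0$,
$$\delta:=\Pr(\|p-p'\|_2^2>Kk)\le e^{-k}\qquad\text{for all }k\ge\max\{k_0,2\Psi(v)\}. \tag{11}$$
Integrating (11) proves the upper bound, because $\Psi\ge1$.

Set $\tau=k/v$, so that $\mathcal N\le k$ by monotonicity. Assume $\delta>0$, and from now on condition on the event in (11). The vector
$$h=\sqrt{Kk}\,(p-p')/\|p-p'\|_2$$
has a symmetric law. It satisfies $\|h\|_\infty\le1$, $\|Dh\|_1\le2v$ and $\|h\|_2^2=Kk$. By (10), $\mathbb E\,e^{\langle u,h\rangle}=\mathbb E\cosh\langle u,h\rangle\le\delta^{-1}e^{\|u\|_2^2/2}$ for fixed $u$. For any finitely valued random vector $u$, the Donsker–Varadhan inequality therefore gives
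$$\mathbb E\langle u,h\rangle\le I(h;u)+\tfrac12\mathbb E\|u\|_2^2+\log(1/\delta). \tag{12}$$

Let $t$ range over the powers of two in $[1/(2\sqrt n),1]$. Let $A_t$ have the smallest boundary among the sets $\{h>s\}$ with $s\in[t/2,t)$. By the coarea formula, $\sum_tt|\partial A_t|\le4v$. Also $\{h\ge t\}\subset A_t\subset\{h>t/2\}$ and $\mathbb E\|h_+\|_2^2=Kk/2$. Coordinates below $n^{-1/2}$ contribute at most $1$ to $\|h_+\|_2^2$, so
$$Kk/10\le Q:=\sum_tt^2\,\mathbb E|A_t|\le3Kk.$$

Put $B_t=A_t\cap N_{\epsilon t}$ and $f=\sum_tt\mathbf 1_{B_t}$. If $A_t$ is admissible, then $w(A_t)\ge e^{-k}$. As $|A_t|\le4Kk/t^2$, Lemma 1(a) gives $|B_t|\ge|A_t|/2$, provided that $e^k>4k/\epsilon$. We choose $k_0$ to ensure this. If $A_t$ is not admissible, then
$$t^2|A_t|\le\tau t|\partial A_t|\max(t,\,t|\partial A_t|/v)\le4\tau t|\partial A_t|,$$
and these terms sum to at most $16k$. Since $0\le f\le4h_+$, we obtain, for small $\epsilon$,
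$$\mathbb E\langle f,h\rangle\ge(Q-16k)/4\ge Kk/50,\qquad\mathbb E\|f\|_2^2\le8Kk.$$

Apply Proposition 1 to each $A_t$ with $\theta=\epsilon t$, conditionally independently given $h$. By (3), the corresponding quantities $\mathcal E_t$ satisfy $\sum_tt^2\mathcal E_t\lesssim\epsilon^{-2}k=\epsilon Kk$. Let $\widehat f=\sum_tt\mathbf 1_{\widehat A_t}$. A sum of distinct powers of two is at most twice its largest term, so
$$\mathbb E\|\widehat f-f\|_2^2\le4\sum_tt^2\,\mathbb E|\widehat A_t\triangle B_t|\lesssim\epsilon^{1/8}Kk.$$
By conditional independence,
$$I(h;\widehat f)\le\sum_tI(A_t;\widehat A_t)\lesssim\epsilon Kk.$$
For small $\epsilon$ we thus have $\mathbb E\langle\widehat f,h\rangle\ge Kk/60$ and $\mathbb E\|\widehat f\|_2^2\le9Kk$. Taking $u=\widehat f/600$ in (12) gives $\log(1/\delta)\ge(c-C\epsilon)Kk\ge k$. This proves (11). ∎

### B.3 Lower bound

Now let $k=\Psi(v)/2\ge1/2$ and $\tau=k/v$. The definition of $\Psi$ gives $\mathcal N=\mathcal N(\tau,v)\ge k$. Take an optimal packing $(S_i)$, with disjoint parts $S_i'$, and put
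$$\ell_i=1+\frac{\tau^2|\partial S_i|^2}{|S_i|},\qquad a_i=\frac18\Big(\frac{\ell_i}{|S_i|}\Big)^{1/2},\qquad\pi_i=\frac{k\,w(S_i)}{4\ell_i\mathcal N}.$$
Admissibility gives $\ell_i\le3k$ and $a_i\le1/4$. Moreover $a_i|\partial S_i|\le\ell_i/(8\tau)$, $\pi_i\le e^{1-\ell_i}/4$ and $\sum_i\pi_i\ell_i=k/4$.

Take independent variables $\eta_i\sim\mathrm{Bernoulli}(\pi_i)$ and $U$ uniform on $[0,1]$. Define
$$p_x=\tfrac14+\operatorname{dist}\Big(U+\sum_i\eta_ia_i\mathbf 1_{S_i}(x),\ \mathbb Z\Big)\in[\tfrac14,\tfrac34].$$
The event $\Omega_i=\{\sum_{j\ne i}\eta_j\ell_j\le k\}$ has probability at least $3/4$. On it, $\|Dp\|_1\le4k/(8\tau)\le v$. Hence the maximal risk of any estimator $\widetilde p$ is at least
$$\sum_i\mathbb E\Big[\mathbf 1_{\Omega_i}\sum_{x\in S_i'}(\widetilde p_x-p_x)^2\Big].$$

Condition on $U$ and $(\eta_j)_{j\ne i}$. Let $P_0,P_1$ be the laws of $Y$ for $\eta_i=0,1$. Let $\Delta_i$ be the Euclidean distance between the two values of $p$ restricted to $S_i'$. We have
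$$\mathbb E_{P_1}(dP_1/dP_0)\le(1+16a_i^2/3)^{|S_i|}\le e^{\ell_i/12}.$$
By Markov's inequality, $\pi_iP_1(Y)\le(1-\pi_i)P_0(Y)$ with $P_1$-probability at least $1/2$. The conditional risk on $S_i'$ is therefore at least
$$\frac{\Delta_i^2}2\sum_y\min\{(1-\pi_i)P_0(y),\,\pi_iP_1(y)\}\ge\frac{\pi_i\Delta_i^2}4.$$
An interval of length $a_i$ with uniform phase avoids $\frac12\mathbb Z$ with probability at least $1/2$. So $\mathbb E_U\Delta_i^2\ge|S_i'|a_i^2/2\gtrsim\ell_i$. Summing over $i$ gives $R^*(v)\gtrsim\sum_i\pi_i\ell_i=\Psi(v)/8$. ∎

### B.4 Gaussian noise

Delete the condition $\tau|\partial S|\le|S|$. Lemma 1(b) then gives $\tau|\partial S|\ge\sqrt{u|S|}$, so (4) holds for all $0<\alpha\le\beta$. The iteration can be continued until all radii vanish. Lemma 3 thus holds for every $\beta>0$, without its first term.

Step 3 alone, with $Z$ constant, now proves Proposition 1 for every $\theta>0$. In B.2, use the minimax theorem for the Gaussian sequence model, and let $t$ range up to $2\sqrt{Kk}$. The exponent in (10) becomes $2\|u\|_2^2$, and we take $u=\widehat f/2400$. In B.3, take $p=\sum_i\eta_ia_i\mathbf 1_{S_i}$.

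## Appendix C. Proof of Theorem 2

### C.1 Reduction to flows

Put $\Lambda=n\lambda/2$ and $\mathcal K=\{D^\top z:\|z\|_\infty\le1\}$. The support function of $\mathcal K$ is $f\mapsto\|Df\|_1$. By the coarea formula, a vector $g$ with $g(V)=0$ lies in $\Lambda\mathcal K$ if and only if
$$|g(S)|\le\Lambda|\partial S|\quad\text{whenever }|S|\le n/2. \tag{13}$$
We also use convex concentration. A convex 1-Lipschitz function of independent $[0,1]$-valued variables exceeds its mean by $u$ with probability at most $e^{-u^2/2}$ (Boucheron, Lugosi and Massart, 2013, Theorem 6.10).

**Lemma 4.** *For every $\lambda>0$, (2) holds with probability at least $1-\delta$ if $C\mathcal N(\tau,v)$ is replaced by $4\,\mathbb E\operatorname{dist}^2(\xi,\Lambda\mathcal K)$.*

*Proof.* Let $h=\widehat p_\lambda-p^*$ and $\Delta=\operatorname{dist}(\xi,\Lambda\mathcal K)$. The optimality condition gives
$$\|h\|_2^2\le\langle\xi,h\rangle+\Lambda(\|Dp^*\|_1-\|D\widehat p_\lambda\|_1).$$
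Since $\langle\xi,h\rangle\le\Delta\|h\|_2+\Lambda\|Dh\|_1$, the triangle inequality yields
$$\|h\|_2^2\le\big(\Delta+n\lambda\sqrt{|T|}/\kappa_T\big)\|h\|_2+n\lambda\|(Dp^*)_{T^c}\|_1.$$
Hence $\|h\|_2^2$ is at most $2\Delta^2$ plus the first two terms of (2). Convex concentration applied to $\Delta$ completes the proof. ∎

Let $\bar\xi$ be the average of the $\xi_x$. In Case 2, $\xi-\bar\xi\mathbf 1$ always satisfies (13) with $\Lambda=2/h$. Lemma 4 then gives risk $O(1+v/h)$, as claimed there.

### C.2 A linear flow

**Lemma 5.** *Let $\ell:V\to[0,1]$, let $L\in[1,k]$ be a real number, and put $\nu=\ell/10+2e^LM$. For every pseudometric $d$,*
$$\sum_x\min\{(L\ell_x)^{1/2},\ell_x^{1/4}\}\,r_x(1)\lesssim\tau|d|.$$

*Proof.* Call the minimum $\mu_x$. If $\nu(S)<1$, then $M(S)<e^{-L}/2$, so Lemma 1(b) applies with $u=L$. Thus
$$\mu(S)\le\min\{\sqrt{L|S|\ell(S)},\ |S|\ell(S)^{1/4}\}\lesssim\nu(S)^{1/4}\,\tau|\partial S|.$$
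Iterate Lemma 2 at $\alpha=256^{-j}$ for $j\ge0$. The costs $2^j4^{-j}\tau|d|$ are summable, and the radii eventually vanish wherever $\mu_x>0$. ∎

**Proposition 2.** *There is $R\in\mathbb R^{m\times n}$ with $\|\mathrm{Id}-D^\top R\|_F^2\lesssim\mathcal N$ whose rows have Euclidean norm at most*
$$\bar\rho=C\tau(\log\log n+k^{-1}\log n)^{1/2}.$$

*Proof.* For an $n\times n$ matrix $F$ with rows $F_x$, let $d_F(x,y)=\|F_x-F_y\|_2$. In this proof, $o$ is placed at a sufficiently large common distance from all vertices. By minimax duality, it suffices to show that
$$\operatorname{tr}F\le C\sqrt{\mathcal N}+\bar\rho\,|d_F|\qquad\text{whenever }\|F\|_F\le1.$$

For $s\in2^{\mathbb Z}$, let $j_s$ be the number of singular values of $F$ in $[s,2s)$. Let $U_s(x)\in\mathbb R^{j_s}$ list the values at $x$ of the corresponding left singular vectors. With $d_s(x,y)=s\|U_s(x)-U_s(y)\|_2$, we have
$$\operatorname{tr}F\le2\sum_ssj_s,\qquad\sum_sd_s^2\le d_F^2.$$

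For $j_s>0$, put $L_s=\lfloor\log\{j_s/(360\mathcal N)\}\rfloor$. Indices with $L_s<1$ contribute at most $\sum_s\min(Cs\mathcal N,1/s)\lesssim\sqrt{\mathcal N}$. Among the indices sharing a value $L_s\ge1$, keep only the largest. This loses a constant factor, since their $j_s$ are comparable. The remaining $L_s$ are distinct integers in $[1,\log n]$.

Put $\ell_{x,s}=\|U_s(x)\|_2^2\le1$, so that $\sum_x\ell_{x,s}=j_s$. When $\ell_{x,s}>0$, let $B_{x,s}$ and $B'_{x,s}$ be the closed $d_s$-balls about $x$ of radii $s\sqrt{\ell_{x,s}}/3$ and $s\sqrt{\ell_{x,s}}/2$. Every unit vector $u$ satisfies $\sum_y\langle U_s(y),u\rangle^2=1$. Taking $u$ parallel to $U_s(x)$ gives
$$|B'_{x,s}|\le4/\ell_{x,s},\qquad\text{and hence}\qquad\sum_{y\in B'_{x,s}}\ell_{y,s}\le9.$$
If $y\in B_{x,s}$, then $x\in B'_{y,s}$. Therefore $\sum_x\ell_{x,s}M(B_{x,s})\le9\mathcal N$.

Call $(x,s)$ *good* if $\ell_{x,s}>0$ and $M(B_{x,s})<e^{-L_s}/20$. By Markov's inequality, good pairs carry at least half of each $j_s$. It remains to bound $\sum s\,\ell_{x,s}$ over good pairs. Write $L_s'=\min(L_s,k)$.

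*Good pairs with $\ell_{x,s}\le(L_s')^{-2}$.* Apply Lemma 5 with $\ell_{\cdot,s}$, $L_s'$ and $d_s$. Goodness gives $\nu(B_{x,s})<1$, so $r_x(1)\ge s\sqrt{\ell_{x,s}}/3$. These pairs contribute at most
$$C\tau\sum_s\frac{|d_s|}{\sqrt{L_s'}}\le C\tau|d_F|\Big(\sum_s\frac1{L_s'}\Big)^{1/2}\lesssim\tau|d_F|\Big(\log\log n+\frac{\log n}k\Big)^{1/2},$$
by the Cauchy–Schwarz inequality on each edge.

*The other good pairs.* Fix $i\ge0$ and consider those with $4^{-i-1}<\ell_{x,s}\le4^{-i}$. They have $2^i<L_s'$. If there are any, apply Lemma 5 with $\ell\equiv4^{-i-1}$, $L=2^i$ and $d_F$. This gives $\sum_xr_x(1)\lesssim2^{i/2}\tau|d_F|$.

Again $\nu(B_{x,s})<1$, and $d_F\ge d_s$, so $r_x(1)\ge s2^{-i}/6$. For fixed $x$ the sum over $s$ is geometric, so $\sum_ss\,\ell_{x,s}\le12\cdot2^{-i}r_x(1)$. These pairs therefore contribute at most $C2^{-i/2}\tau|d_F|$, which is summable in $i$. ∎

To prove Theorem 2, suppose that $\Lambda\ge\bar\rho\sqrt{2\log n}$. By Hoeffding's inequality, $\|R\xi\|_\infty\le\Lambda$ except with probability $2mn^{-4}\le n^{-2}$. Since $\|\xi\|_2^2\le n$,
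$$\mathbb E\operatorname{dist}^2(\xi,\Lambda\mathcal K)\le\|\mathrm{Id}-D^\top R\|_F^2+1\lesssim\mathcal N.$$
Lemma 4 gives (2). For the last assertion, take $R=(D^\dagger)^\top$. Its rows have norm at most $\rho$, and $\|\mathrm{Id}-D^\top R\|_F=1$. ∎

## Appendix D. Proof of Theorem 3

**Lemma 6.** *Let $\Lambda_0\ge1$. Then $R_{\rm TV}(v)\gtrsim\Lambda_0v$ under the following two conditions.*

*(a) When $p^*\equiv1/2$, there are $q\ge v$ random vectors $f_i$ with disjoint supports such that $\|f_i\|_2\le1$, $\|Df_i\|_1\le1$ and $\mathbb E\langle\xi,f_i\rangle\ge2\Lambda_0$.*

*(b) There are disjoint sets $B,B'$ with $|B|=|B'|\gtrsim\Lambda_0v$, $|\partial B|\le v$ and $\frac12(\mathbf 1_B-\mathbf 1_{B'})\in\Lambda_0\mathcal K$.*

*Proof.* By Moreau's decomposition, $Y-\widehat p_\lambda$ is the projection of $Y$ on $\Lambda\mathcal K$.

If $\Lambda\le\Lambda_0$, take $p^*\equiv1/2$ and $f=\sum_if_i$. Then $\langle\widehat p_\lambda-p^*,f\rangle\ge\langle\xi,f\rangle-\Lambda q$, so $\mathbb E\|\widehat p_\lambda-p^*\|_2\ge\Lambda_0\sqrt q$.

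If $\Lambda\ge\Lambda_0$, take $p^*=\mathbf 1_B$, so that $Y=\mathbf 1_B$. Then $\|\widehat p_\lambda\|_2=\operatorname{dist}(\mathbf 1_B,\Lambda\mathcal K)\le\sqrt{|B|/2}$. Hence $\|\widehat p_\lambda-p^*\|_2^2\gtrsim|B|$. ∎

### D.1 The grid

The rate of $R^*$ comes from Case 1. For a vector $g$ on a square of side $s\ge3$, put $\|g\|_*=\max_{A\ne\emptyset}|g(A)|/\operatorname{Per}(A)$. Here $\operatorname{Per}(A)$ counts boundary edges in $\mathbb Z^2$. Let $g$ be standard Gaussian and let $\varepsilon$ be a vector of independent uniform signs. We use two published results.

- Ding and Wirth (2023, Theorem 1.6 and §2.4): $\mathbb E\|g\|_*\asymp(\log s)^{3/4}$. They consider connected sets, and the maximum is always attained at one.
- Bednorz and Latała (2014): every finite set $\mathcal F$ of vectors is contained in a sum $\mathcal F_1+\mathcal F_2$ such that $\sup_{\mathcal F_1}\|f\|_1$ and $\mathbb E\sup_{\mathcal F_2}\langle g,f\rangle$ are both at most $C\,\mathbb E\max_{\mathcal F}\langle\varepsilon,f\rangle$.

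*Upper bound.* Let $|A|\le n/2$. At most $|\partial A|$ rows and columns are partly filled by $A$, and at most $2|A|/\sqrt n\lesssim|\partial A|$ are full. Thus $\operatorname{Per}(A)\lesssim|\partial A|$. By (13), $\xi-\bar\xi\mathbf 1\in\Lambda\mathcal K$ as soon as
$$\Lambda\ge C(\|\xi\|_*+\sqrt n\,|\bar\xi|).$$
The right side is convex and $O(1)$-Lipschitz in $\xi$. Symmetrization and contraction give $\mathbb E\|\xi\|_*\lesssim\mathbb E\|g\|_*$. So, for $\Lambda=C'(\log n)^{3/4}$, the condition fails with probability at most $1/n$. Hence $\mathbb E\operatorname{dist}^2(\xi,\Lambda\mathcal K)\le2$, and Lemma 4 applies.

*Lower bound.* Take a square of side $s\asymp n^{1/5}$, tiled by subsquares of side $b\asymp\sqrt{\log n}$. Let $P$ average over each subsquare. On each subsquare, $g-Pg=D^\top z$ with $z=(D^\dagger)^\top g$, where $D$ is the incidence matrix of that subsquare. The coordinates of $z$ have variance $O(\log b)$ (Hütter and Rigollet, 2016, Proposition 4). Therefore
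$$\mathbb E\|g-Pg\|_*\lesssim(\log n\,\log\log n)^{1/2},\qquad\text{so}\qquad\mathbb E\|Pg\|_*\gtrsim(\log n)^{3/4}.$$

Apply the Bednorz–Latała theorem to $\mathcal F=\{\pm\mathbf 1_A/\operatorname{Per}(A)\}$. On $\mathcal F_1$ use $\mathbb E\|Pg\|_\infty\lesssim1$. On $\mathcal F_2$ use Jensen's inequality with $Pg=\mathbb E(g\mid Pg)$. This gives $\mathbb E\|Pg\|_*\lesssim\mathbb E\|\varepsilon\|_*$.

When $p^*\equiv1/2$ we have $\xi=\varepsilon/2$. The maximizing elements of $\mathcal F$ in $\lceil v\rceil$ disjoint squares therefore give (a), with $\Lambda_0=c(\log n)^{3/4}$.

For (b), put $j=\lfloor\Lambda_0\rfloor$ and take $\lfloor v/(4j)\rfloor$ disjoint rectangles of height $j$ and width $2j$. Let $B$ and $B'$ be the unions of their left and right halves. Moving half a unit from each vertex of $B$ by $j$ steps to the right loads each edge by at most $j/2$. ∎

### D.2 The diamond graphs

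Let $H_0$ be a single edge from a source to a sink. The graph $H_{j+1}$ has a source, a sink and four hubs. Each hub carries $16^j$ pendant leaves. A first copy of $H_j$ runs from the source to the hub, and a second runs from the hub to the sink.

By induction, $H_j$ has $4^j$ edge-disjoint paths from source to sink, and both terminals have degree $4^j$. For $j\ge1$, it has between $16^j/4$ and $16^j$ interior vertices. We take $G=H_{4J}$, so that $\log n\asymp J$.

*Minimax risk.* Two-colour $H_j$, with $b$ bichromatic edges. We claim that the number of interior vertices coloured differently from the source is at most
$$b\Big(1+3\sum_{i<j,\ 4^i\le b}4^i\Big)\le5b^2.$$
To pass from $j$ to $j+1$, note that at most $b4^{-j}\mathbf 1\{4^j\le b\}$ hubs differ from the source. Each such hub, with its leaves and its second copy, accounts for at most $3\cdot16^j$ vertices. Every other differing vertex is counted by the induction hypothesis or by a bichromatic leaf edge. This proves the claim.

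Consequently $|S|\le6|\partial S|^2$ whenever $|S|\le n/2$, and $\mathcal N\le3+ne^{-\tau^2/6}$. Theorem 1 gives $R^*(v)\lesssim v\sqrt{\log n}$.

*Condition (a).* Build a set $A$ of interior vertices of $H_j$ recursively, treating each hub as follows.

- If the noise on its leaves has positive sum, take the hub, its leaves and the interior of its first copy. Then recurse in its second copy.
- Otherwise, recurse in its first copy only.

Together with the source, $A$ has $4^j$ boundary edges in $H_j$, so $|\partial A|\le2\cdot4^j$. By independence, $g_j=\mathbb E\,\xi(A)$ satisfies $g_{j+1}\ge4(g_j+c4^j)$. Hence $g_j\ge cj4^j$.

For large $J$, the graph $G$ contains $8^{3J}\ge\sqrt n$ copies of $H_J$ with disjoint interiors. The vectors $\mathbf 1_A/(2\cdot4^J)$ in these copies give (a), with $\Lambda_0=c'\log n$ and $c'\le1/2$.

*Condition (b).* Choose $i$ with $4^i\le\Lambda_0<4^{i+1}$. Take $\lfloor v/(2\cdot4^i)\rfloor$ copies of $H_{i+1}$ with disjoint interiors. In each copy, put one hub and its leaves in $B$, and another hub and its leaves in $B'$. Then $|\partial B|\le v$ and $|B|\gtrsim\Lambda_0v$.

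Routing through the source of each copy realizes $\frac12(\mathbf 1_B-\mathbf 1_{B'})$ with load at most $(16^i+1)/(2\cdot4^i)\le\Lambda_0$. Lemma 6 completes the proof. ∎
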